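\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{assum}{Assumption}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}

\title{The sharp Strichartz inequalities for the wave equation in the three-dimensional ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to endpoints, the Strichartz estimates for the Dirichlet wave equation in the unit ball of $\R^3$. At an admissible pair $(q,r)$, the loss of derivatives with respect to free space is exactly $\frac1{21}(\frac{20}q+\frac{16}r-9)_+$. Every smooth bounded domain of $\R^3$ loses at least as much, which strengthens Ivanovici's counterexample, and some convex domains lose strictly more. Thus the sharp range depends on the domain, and no bounded domain does better than the ball. The upper bound rests on an incidence theorem, which measures the impossibility of mapping a flat strip isometrically into the sphere.
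\end{abstract}

2020 Mathematics Subject Classification: 35L20, 35B45, 58J32.

\section{Introduction}
Let $\Omega$ be a compact Riemannian manifold of dimension three with smooth boundary. Write $\Delta$ for its Dirichlet Laplacian, $P=\sqrt{-\Delta}$, and $H^s$ for the domain of $P^s$. We study the solutions of
\begin{equation}
\square u:=(\partial_t^2-\Delta)u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad u|_{\partial\Omega}=0,
\end{equation}
and the Strichartz inequalities
\begin{equation}\label{str}
\|u\|_{L^q([0,1],L^r(\Omega))}\le C\big(\|u_0\|_{H^s}+\|u_1\|_{H^{s-1}}\big).
\end{equation}
We call $(q,r)\in[2,\infty]^2$ admissible if $\frac1q+\frac1r\le\frac12$, and we set
\[
\gamma=\frac32-\frac3r-\frac1q,\qquad s_\Omega(q,r)=\inf\{s\ge0:\ \eqref{str}\text{ holds}\}.
\]
Scaling gives $s_\Omega\ge\gamma$, and $s_\Omega-\gamma$ is the loss of derivatives. At admissible pairs there is no loss in $\R^3$ (see \cite{KT}), nor when the boundary is strictly concave \cite{SS1}.

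Ivanovici \cite{I1,I2} discovered that gliding rays force a loss. It is at least $\frac16(\frac14-\frac1r)$ when $\frac1q+\frac1r=\frac12$ and $r>4$, and \eqref{str} with $s=\gamma$ requires $\frac{24}q+\frac{20}r\le11$. She asked in \cite{I2} for the sharp range of exponents. Ivanovici, Lebeau and Planchon later improved both the negative and the positive results on a two-dimensional model \cite{ILP2,ILP3}, but in dimension three their examples give the same condition as \cite{I2}.

Positive results in general domains were obtained by Burq, Lebeau and Planchon \cite{BLP} and by Blair, Smith and Sogge \cite{BSS}, building on \cite{SS2}. For strictly convex domains, the optimal dispersive estimate was found in \cite{ILP1,ILLP}, and Ivanovici, Lascar, Lebeau and Planchon \cite{ILLP} proved \eqref{str} with $s=\gamma$ for $\frac{12}q+\frac{10}r<5$. Gao, Zhang and Zhang \cite{GZZ} recently obtained the range $\frac{12}q+\frac{10}r\le5$, $q\ge\frac{22}5$, $r<\infty$, without convexity. These results leave a gap even in the ball.

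We close this gap for the unit ball $\B\subset\R^3$. Neither of the two known conditions is the right one.

\begin{thm}\label{main}
For every admissible pair,
\[
s_{\B}(q,r)=\gamma+\frac1{21}\Big(\frac{20}q+\frac{16}r-9\Big)_+ .
\]
Moreover, \eqref{str} holds in $\B$ with $s=\gamma$ whenever $r<\infty$ and
\begin{equation}\label{range}
\frac1q+\frac1r<\frac12,\qquad \frac{20}q+\frac{16}r<9 .
\end{equation}
\end{thm}

The lower bound only needs the geometric hypothesis of \cite{I2}.

\begin{assum}\label{as}
Some principal curvature of $\partial\Omega$ is positive at some point, with the sign convention for which those of $\partial\B$ are positive.
\end{assum}

Every smooth bounded domain of $\R^3$ satisfies it, at a boundary point farthest from the origin.

\begin{thm}\label{lower}
Under Assumption \ref{as}, $s_\Omega(q,r)\ge s_\B(q,r)$ for every admissible pair.
\end{thm}

The following example shows that this inequality can be strict.

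\begin{prop}\label{cyl}
Let $\Omega\subset\R^3$ be a smooth bounded domain which coincides with the cylinder $\{x_1^2+x_2^2<1\}$ for $|x_3|<1$. Then $s_\Omega(q,r)\ge\gamma+\frac19(\frac9q+\frac7r-4)$.
\end{prop}

\begin{rmq}
On the line $\frac1q+\frac1r=\frac12$, the loss in the ball is $\frac4{21}(\frac14-\frac1r)_+$. So the threshold $r=4$ of \cite{I2} is exact for the ball, while the constant $\frac16$ is optimal in no bounded domain of $\R^3$. The $L^4_{t,x}$ estimate holds in $\B$ for all $s>\frac12$. As $r\to\infty$ the critical time exponent tends to $\frac{20}9$; the limit was known to lie in $[\frac{24}{11},\frac{12}5]$.
\end{rmq}

\begin{rmq}
The estimate in $L^{5/2}L^{17}$ with $s=\gamma$ holds in the ball and fails in the domains of Proposition \ref{cyl}, which may be convex. The answer to the question of \cite{I2} therefore depends on the domain. We do not decide whether the infimum $s_\B$ is attained outside \eqref{range}, and we do not treat other dimensions.
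\end{rmq}

Let us describe the mechanism. A packet of frequency $1/h$ which bounces at distance $a$ from the boundary is largest when it touches its caustic. We spread it over a strip of width $a$ in the second tangential direction, and tilt it so that at every moment some part of it is on the caustic. For a suitable tilt, the normal and transverse dispersions cancel. In the cylinder this cancellation lasts for a unit time. In the ball it lasts for a time $\tau$ only if a flat $\tau\times a$ rectangle can be laid on the sphere with errors of size $h$ in the distances, that is, if $a^2\tau\lesssim h$. The main point of the upper bound is that curvature also prevents a sizeable \emph{fraction} of the distances from being preserved, by any measurable map (Proposition \ref{inc}).

We borrow the decomposition by angle of incidence from \cite{SS2,BSS}. The passage from modes to reflections by Poisson summation, and the balance between short-time estimates and kernel bounds, come from \cite{ILP3,ILLP}. Our counterexample modifies the Airy packets of \cite{ILP2} and, as in \cite{I2}, is only an approximate solution. The proof of Proposition \ref{inc} uses the counting method of \cite{KST} and a three-circle argument in the spirit of \cite{KW}.

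Section \ref{red} reduces the upper bounds to a kernel estimate, which is proved in Section \ref{ker}. Section \ref{cex} contains the counterexamples. The incidence theorem is proved in the Appendix.

We write $X\lesssim Y$ for $X\le CY$, $X\simeq Y$ for $X\lesssim Y\lesssim X$, and $X\lessapprox Y$ if $X\le C_\epsilon h^{-\epsilon}Y$ for all $\epsilon>0$. The parameter $h$ is small, ``negligible'' means $O(h^\infty)$, and $\chi$ denotes various smooth cut-offs.

\section{Reduction to a kernel estimate}\label{red}

\subsection{Approximate solutions}
\begin{lemma}\label{tr}
Let $P$ act on $\Omega$ or on $\R^3$, and let $0\le s<\frac32$. Assume that
\[
\|e^{itP}1_{[0,\Lambda]}(P)f\|_{L^q([0,1],L^r)}\lesssim\Lambda^s\|f\|_{L^2}\qquad(\Lambda\ge1).
\]
If $w\in L^2(\R,H^2)$ has only positive time frequencies of size $\simeq1/h$, then for $h\le\tau\le1$
\[
\|w\|_{L^q([0,1],L^r)}\lesssim h^{-s}\big(\tau^{-1/2}\|w\|_{L^2_{t,x}}+h\tau^{1/2}\|\square w\|_{L^2_{t,x}}\big).
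\]
\end{lemma}
\begin{proof}
Write $w=\int e^{it\mu}e^{itP}f_\mu\,d\mu$. Since $D_t+P\gtrsim1/h$ on the spectrum of $w$,
\[
\int\|f_\mu\|\,d\mu\lesssim\tau^{-1/2}\big(\|w\|+\tau\|(D_t-P)w\|\big)\lesssim\tau^{-1/2}\|w\|+h\tau^{1/2}\|\square w\|.
\]
This handles the part of $w$ with $P\le C/h$. The part with $P\simeq\Lambda\ge C/h$ has $L^2$ norm $\lesssim\Lambda^{-2}\|\square w\|$ and involves only $|\mu|\lesssim\Lambda$. It contributes $\Lambda^{s-3/2}\|\square w\|$, which we sum over dyadic $\Lambda$.
\end{proof}

\subsection{The estimate between two reflections}
In $\B$ write $x=\rho\sigma$ with $\sigma\in S^2$. Let $\nu=\ell+\frac12$, and let $j_{\nu,k}$ be the positive zeros of $J_\nu$. The normalized eigenfunctions of $P$ with eigenvalue $j_{\nu,k}$ are the products of a spherical harmonic of degree $\ell$ with
\[
\phi_{\nu,k}(\rho)=\sqrt2\,\rho^{-1/2}J_\nu(j_{\nu,k}\rho)/|J_\nu'(j_{\nu,k})| .
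\]
We take $j_{\nu,k}\simeq1/h$. The angle of incidence $\arccos(\nu/j_{\nu,k})$ is $\gtrsim h^{1/3}$, because $j_{\nu,1}-\nu\gtrsim\nu^{1/3}$. For dyadic $\alpha\le1$, let $\mathcal H_\alpha$ be the span of the eigenfunctions for which this angle is $\simeq\alpha$, and put $\lambda=\alpha^3/h\gtrsim1$.

The function $\sqrt zJ_\nu(z)$ solves $y''+(1-\ell(\ell+1)z^{-2})y=0$. By Sturm comparison, the eigenvalues in $\mathcal H_\alpha$ with a given $\nu$ are $\gtrsim1/\alpha$ apart. Hence \cite{MV}, for every interval $J$,
\begin{equation}\label{sieve}
\int_J\Big|\sum_k f_ke^{itj_{\nu,k}}\Big|^2dt\lesssim(|J|+\alpha)\sum_k|f_k|^2 .
\end{equation}

\begin{lemma}\label{short}
If $(q,r)\ne(2,\infty),(\infty,\infty)$ is admissible and $f\in\mathcal H_\alpha$, then
\[
\|e^{itP}f\|_{L^q([0,\alpha],L^r(\B))}\lesssim h^{-\gamma}\|f\|_{L^2}.
\]
\end{lemma}
\begin{proof}
The formula for $\phi_{\nu,k}$ extends $u=e^{itP}f$ to a free wave on $\R^3$. The function $y=\rho\phi_{\nu,k}$ solves $y''+Qy=0$, where $Q=j_{\nu,k}^2-\ell(\ell+1)\rho^{-2}$ is nondecreasing and $\simeq\alpha^2h^{-2}$ on $[1,1+2\alpha^2]$. So $y^2+y'^2/Q$ is nonincreasing there. As $y(1)=0$ and $|y'(1)|=\sqrt2j_{\nu,k}$, we get $|\phi_{\nu,k}|\lesssim\alpha^{-1}$ and $|\phi'_{\nu,k}|\lesssim h^{-1}$ on this interval.

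Let $w=\psi(t/\alpha)\chi((\rho-1)/\alpha^2)u$. Here $\widehat\psi\in C_0^\infty$, $|\psi|\ge1$ on $[0,1]$, $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. By \eqref{sieve},
\[
\|w\|_{L^2}\lesssim\alpha^{1/2}\|f\|,\qquad\|\square w\|_{L^2}\lesssim\alpha^{1/2}\big((h\alpha)^{-1}+\alpha^{-4}\big)\|f\|\lesssim\alpha^{-1/2}h^{-1}\|f\|.
\]
Apply the Euclidean Strichartz estimates and Lemma \ref{tr} with $\tau=\alpha$.
\end{proof}

This settles the angles $\alpha\ge\alpha_0$, for any fixed $\alpha_0>0$. From now on $\alpha$ is small. The eigenfunctions are then exponentially small for $\rho\le\frac12$. We may also restrict $\sigma$ to a small cap $U$, and $t$ to a short interval $[0,T_0]$.

\subsection{Localization with respect to the caustic}
Let $-z_k$ be the zeros of $\Ai$, and put
\begin{equation}\label{mu}
\mu_k=\tfrac23z_k^{3/2}=\pi(k-\tfrac14)+O(1/k).
\end{equation}
The remainder is a symbol of order $-1$ in $k$, by the asymptotics of the Airy phase (see \cite[Lemma 1]{ILP2}). For $\nu=\omega\cos\beta$ set
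\[
\Psi(\nu,\omega)=\omega(\sin\beta-\beta\cos\beta),\qquad\text{so that}\quad\partial_\omega\Psi=\sin\beta,\quad\partial_\nu\Psi=-\beta .
\]
Define $\omega_k(\nu)$ by $\Psi(\nu,\omega_k(\nu))=\mu_k$. We use the leading terms of Olver's uniform expansions \cite{Ol}, \cite[\S10.20(i), \S10.21(viii)]{NIST}. For $\frac14\le s\le2$, and for the zeros under consideration,
\begin{equation}\label{olver}
\begin{gathered}
J_\nu(\nu s)=\nu^{-1/3}g(s)\Big[\Ai(\nu^{2/3}\zeta(s))+O\big(\nu^{-1}\langle\nu^{2/3}\zeta(s)\rangle^{-1/4}\big)\Big],\\
j_{\nu,k}=\omega_k(\nu)+O(h),\qquad|J'_\nu(j_{\nu,k})|\simeq(h\alpha)^{1/2}.
\end{gathered}
\end{equation}
Here $g>0$ and $\zeta$ are smooth, $\zeta'<0$, and $\frac23(-\zeta(s))^{3/2}=\Psi(1,s)$ for $s\ge1$.

The caustic of a mode has radius $c=\cos\beta$, with $1-c\simeq\alpha^2$. We make a Whitney decomposition of the pairs $(\rho,c)$ relative to the diagonal, stopped at the scale $h^{2/3}$. It consists of rectangles $I\times W$ with
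\begin{equation}\label{delta}
|W|=\alpha^2\delta\gtrsim h^{2/3},\qquad\delta\text{ dyadic and less than a small constant}.
\end{equation}
They are of three types:
\begin{enumerate}
\item $|I|=|W|\simeq h^{2/3}$ and $\dist(I,W)\lesssim|W|$;
\item $|I|=|W|\le\dist(I,W)\lesssim|W|$;
\item $\delta\simeq1$ and $I=[\frac12,1-C\alpha^2]$, which lies to the left of $W$ at distance $\ge|W|$.
\end{enumerate}
For fixed $\delta$ the intervals $I$ have bounded overlap, and so do the intervals $W$.

Fix a rectangle. Let $\chi_W$ be a bump adapted to $2W$ and equal to $1$ on $\frac32W$. Let $\mathsf w$ multiply the eigenfunctions of index $(\nu,k)$ by
\[
\mathsf w_{\nu,k}=\chi(h\nu)\,\chi_W\big(\nu/\omega_k(\nu)\big)\,(h\alpha)^{-1/2}|J'_\nu(j_{\nu,k})|,\qquad\chi\in C_0^\infty(0,\infty).
\]
This multiplier is bounded, and it is $\simeq1$ on the modes under consideration with $\nu/j_{\nu,k}\in W$. Put $S=1_I(\rho)1_U(\sigma)e^{itP}\mathsf w$. Since $q,r\ge2$, bounded overlap and orthogonality bound the $L^2\to L^qL^r$ norm of the small-angle part of $e^{itP}$, at frequency $1/h$, by
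\begin{equation}\label{sum}
C\sum_{\alpha,\delta}\ \sup_{I,W,U}\|S\|_{L^2\to L^qL^r}+O(h^\infty).
\end{equation}

Call $b$ a \emph{symbol} if, as a function of $(\nu,c)$ with $c=\nu/\omega$, it is supported in $\{\nu\simeq1/h,\ c\in2W\}$ and all its derivatives $(\nu\partial_\nu)^i(\alpha^2\delta\,\partial_c)^lb$ are bounded, uniformly in the other variables. By \eqref{olver} and the asymptotics of $\Ai$, we have for $\rho\in I$
\begin{equation}\label{mode}
\mathsf w_{\nu,k}\phi_{\nu,k}(\rho)=\alpha^{-1}\delta^{-1/4}\Big[\sum_\iota e^{i\iota\Psi(\nu,\omega\rho)}b_\iota+O(h)\Big]_{\omega=\omega_k(\nu)}
\end{equation}
with symbols $b_\iota$. The sum is over $\iota=\pm1$ for rectangles of type 2 with $I$ to the right of $W$. Otherwise there is a single term without a phase, and we put $\iota=0$.

The operator $SS^*$ is a convolution in time, with kernel
\[
K(t,x,x')=\frac1{2\pi}\sum_{\nu,k}e^{itj_{\nu,k}}\mathsf w_{\nu,k}^2\,\phi_{\nu,k}(\rho)\phi_{\nu,k}(\rho')\,\nu P_\ell(\cos\varphi).
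\]
Here $P_\ell$ is the Legendre polynomial and $\varphi=d(\sigma,\sigma')$ is the spherical distance. There are $O(\lambda)$ values of $k$, and $O(\delta/h)$ values of $\nu$ for each of them. Hence
\begin{equation}\label{triv}
|K|\lesssim\alpha\delta^{1/2}h^{-3}.
\end{equation}

Write $\|\cdot\|_{q,r}$ for the operator norm from $L^{q'}L^{r'}$ to $L^qL^r$. Fix a large constant $C_0$. We split $K$ smoothly into a part $K_0$ supported in $|t|\lesssim\alpha$, dyadic parts
\[
K_\tau=\chi(t/\tau)K\quad\text{supported in }t\simeq\tau,\qquad N:=\tau/\alpha\ge C_0,\quad\tau\lesssim T_0,
\]
and the adjoints of the latter. Thus $N$ is the order of the number of reflections.

By Fourier inversion, multiplication of a kernel by $\chi((t-t_0)/l)$ or $\chi((\sigma-\sigma')/l)$, with $\chi\in C_0^\infty$, is bounded for $\|\cdot\|_{q,r}$ uniformly in $t_0$ and $l$. Since $q'\le q$, a kernel supported in $|t|\lesssim\tau$ need only be estimated on time intervals of length $O(\tau)$. Lemma \ref{short} therefore gives
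\begin{equation}\label{easy}
\|K_0\|_{q,r}\lesssim h^{-2\gamma},\qquad\|K_\tau\|_{q,r}\lesssim Nh^{-2\gamma}.
\end{equation}
By H\"older's inequality and $q\downarrow2$, these bounds hold with $\lessapprox$ at $(2,\infty)$.

\begin{thm}\label{kernel}
Uniformly in all the localizations,
\[
\|K_\tau\|_{\infty,\infty}\lesssim h^{-\frac52},\quad\|K_\tau\|_{4,4}\lessapprox h^{-1},\quad\|K_\tau\|_{\frac{20}9,\infty}\lessapprox h^{-\frac{21}{10}},\quad\|K_\tau\|_{2,\infty}\lessapprox h^{-2-\frac2{21}} .
\]
\end{thm}

\begin{proof}[Theorem \ref{kernel} implies the upper bounds in Theorem \ref{main}]
The pair $(\infty,\infty)$ is covered by Sobolev embedding. We also have $\|K_\tau\|_{\infty,2}\lesssim1$. In the $(\frac1q,\frac1r)$ plane, $h^{2\gamma}\|K_\tau\|_{q,r}$ is therefore $\lessapprox1$ at $(0,\frac12)$, $(\frac14,\frac14)$ and $(\frac9{20},0)$. It is $\lessapprox h^{-2/21}$ at $(\frac12,0)$, and $\lesssim h^{1/2}$ at the origin. Each of $\alpha,\delta,\tau$ takes $O(\log\frac1h)$ values. Interpolation, \eqref{easy} and \eqref{sum} now give the upper bound for $s_\B$.

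A pair satisfying \eqref{range} is a convex combination of the first three points and the origin, with positive weight on the origin. So $\|K_\tau\|_{q,r}\lesssim h^{\kappa-2\gamma}$ for some $\kappa>0$. Interpolating \eqref{triv} with \eqref{easy} gives $\|K_0\|_{q,r}\lesssim(\alpha\delta)^\kappa h^{-2\gamma}$, after decreasing $\kappa$. Hence \eqref{sum} is $O(h^{-\gamma})$. We sum over dyadic $h$ with the Littlewood--Paley inequality $\|u\|_{L^r}^2\lesssim\sum_h\|\chi(hP)u\|_{L^r}^2$, which holds for $2\le r<\infty$ by \cite{IP}.
\end{proof}

\section{Proof of Theorem \ref{kernel}}\label{ker}

\subsection{The sum over modes}
Replace $j_{\nu,k}$ by $\omega_k(\nu)$, and drop the error in \eqref{mode}. The kernel becomes a sum of at most four terms
\begin{equation}\label{model}
\alpha^{-2}\delta^{-1/2}\sum_{\nu,k}\big[e^{i(t\omega+\Theta)}b\big]_{\omega=\omega_k(\nu)}\nu P_\ell(\cos\varphi),\qquad\Theta=\iota\Psi(\nu,\omega\rho)+\iota'\Psi(\nu,\omega\rho').
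\end{equation}
The square of the main term of \eqref{mode} has integral $O(\delta^{1/2})$ over $I$; for type 3 this follows from the decay of $\Ai$. As \eqref{sieve} also holds for the $\omega_k(\nu)$, the new kernel satisfies
\begin{equation}\label{L2}
\|K_\tau\|_{2,2}\lesssim\tau\delta^{1/2}.
\end{equation}
The difference between the old and the new kernels is thus bounded on $L^2_{t,x}$. It is $O(h^{-2})$ pointwise, by the count that gave \eqref{triv}. So it satisfies all four bounds of Theorem \ref{kernel}, and from now on $K$ denotes the new kernel.

The Mehler--Dirichlet formula $P_\ell(\cos\varphi)=\frac1{\sqrt2\pi}\int_{-\varphi}^\varphi e^{i\nu s}(\cos s-\cos\varphi)^{-1/2}ds$ gives
\[
P_\ell(\cos\varphi)=\sum_\pm e^{\pm i\nu\varphi}p_\pm(\nu,\varphi),\qquad|(\nu\partial_\nu)^ip_\pm|\lesssim(1+\nu\varphi)^{-1/2}.
\]
For fixed $k$ put $\nu=\mu_k\alpha^{-3}v$. Then $\tan\beta-\beta=\alpha^3/v$, and $v\simeq1$ lies in an interval $V$ of length $\simeq\delta$. By homogeneity,
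\[
\omega-\nu=\mu_k\alpha^{-1}G(v),\qquad\Theta=\mu_k\theta(v).
\]
Here $G'=\alpha^{-2}(\beta/\sin\beta-1)$. Hence $G$ has bounded derivatives and $|G''|\simeq1$. Also $|\theta^{(i)}|\lesssim\delta^{3/2-i}$ for $i\ge0$.

Apply Poisson summation in $\ell$. The resulting phases have $\nu$-derivatives
\[
t\beta/\sin\beta\pm\varphi+2\pi p+O(\alpha^3),\qquad p\in\Z .
\]
These have size $\gtrsim\tau+|p|$, unless $p=0$, the sign is $-$, and $\varphi\simeq\tau$. Outside that case, each integration by parts gains at least $h/(\delta\tau)\lesssim h^{1/3}$. So $K_\tau$ is negligible unless $\varphi\simeq\tau$. There, modulo negligible terms, it is a sum of at most four expressions
\begin{equation}\label{modes}
\frac{\delta^{-1/2}}{h^2\tau}\Big(\frac N\lambda\Big)^{1/2}\sum_{k\simeq\lambda}\int_Ve^{i\mu_k(\Phi+\theta)(v)}b(\mu_k,v)\,dv,\qquad\Phi(v)=\frac t\alpha G(v)+\frac{t-\varphi}{\alpha^3}v,
\end{equation}
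where all derivatives $(\mu\partial_\mu)^i(\delta\partial_v)^lb$ are bounded. Taking absolute values gives $|K_\tau|\lesssim h^{-2}\tau^{-1}(\lambda N)^{1/2}\lesssim h^{-5/2}$. This is the first estimate of Theorem \ref{kernel}.

For the others we distinguish two regimes, and use
\begin{equation}\label{interp}
\|\cdot\|_{4,4}^2\le\|\cdot\|_{2,2}\|\cdot\|_{\infty,\infty},\qquad\|\cdot\|_{20/9,\infty}^{10}\le\|\cdot\|_{\infty,\infty}\|\cdot\|_{2,\infty}^9 .
\end{equation}
Fix a small $\epsilon>0$.

\subsection{Few reflections: $N\le C_0\delta^{-1/2}$}
By \eqref{easy} we may assume $N\ge h^{-2\epsilon}$. Then $\delta\ll1$, $|I|=\alpha^2\delta$ and $N\lesssim\lambda^{1/3}$. We apply Poisson summation in $k$ to \eqref{model}. By \eqref{mu}, the term of index $n\in\Z$ is
\begin{equation}\label{refl}
\alpha^{-1}\delta^{-1/2}\sum_\nu\nu P_\ell(\cos\varphi)\int e^{i(t\omega-2n\Psi(\nu,\omega)+\Theta)}b_n\,d\omega .
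\end{equation}
For $|n|\le\lambda$ the $b_n$ are uniformly symbols. For larger $n$ we keep the remainder of \eqref{mu} in the phase.

Let $\cos\beta_0$ be the center of $W$. The $\omega$-derivative of the phase is
\[
t-2n\sin\beta_0+O(|n|\alpha\delta+\alpha\delta^{1/2}),
\]
and $\omega$ ranges over an interval of length $\simeq\alpha^2\delta/h\gtrsim(\alpha\delta^{1/2})^{-1}$. By integration by parts, we may restrict the $n$-th term to
\begin{equation}\label{times}
|t-2n\sin\beta_0|\le h^{-\epsilon}\alpha\delta^{1/2},
\end{equation}
with a negligible total error. These time intervals are disjoint, and only $n\simeq N$ occur. We insert smooth cut-offs to them and to $|\sigma-\sigma'|\simeq\tau$.

The second $\omega$-derivative of the phase in \eqref{refl} is $c^2H/\omega$, where
\[
H=-2n(1-c^2)^{-1/2}+\iota p+\iota'p',\qquad p=(\rho^2-c^2)^{-1/2},\quad p'=(\rho'^2-c^2)^{-1/2}.
\]
With a small constant $c_1$, partition the triples $(c,\rho,\rho')$ into $E_0=\{|H|\ge c_1N/\alpha\}$ and the sets $E_i=\{2^{-i}\le\alpha|H|/(c_1N)<2^{1-i}\}$, $i\ge1$. The latter are empty if $\iota=0$. On them we have $p,p'\simeq\alpha^{-1}\delta^{-1/2}$ and $|\iota p+\iota'p'|\simeq N/\alpha$. Since
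\[
|\iota p^3+\iota'p'^3|\ge\tfrac12|\iota p+\iota'p'|(p^2+p'^2),
\]
each of $\partial_cH$, $\partial_\rho H$, $\partial_{\rho'}H$ has size $\gtrsim N\alpha^{-3}\delta^{-1}$ there. The function $H$ is algebraic. So when two of the three variables are fixed, $E_i$ is a union of $O(1)$ intervals, of length $\lesssim2^{-i}\alpha^2\delta$.

Let $K^{(i)}$ be the part of $K_\tau$ obtained by inserting $1_{E_i}$ in each term \eqref{refl}, and put $R=\lambda N\delta^2$. We estimate the integral by van der Corput's lemma or by the length of its domain, and sum over $\nu$ in absolute value. This gives
\[
|K^{(i)}|\lesssim h^{-2}\tau^{-1}\delta^{-1/2}\min\big(2^{i/2},2^{-i}R^{1/2}\big).
\]
Apart from the smooth cut-offs, the $n$-th term of $K^{(i)}$ is a multiplier in $(\omega,\ell)$. Its values are operators in $\rho$ with kernels $O(\alpha^{-1}\delta^{-1/2}1_{E_i})$. Schur's test and summation over $n$ give $\|K^{(i)}\|_{2,2}\lesssim2^{-i}\tau\delta^{1/2}$. Hence $\|K^{(i)}\|_{4,4}\lesssim2^{-i/4}h^{-1}$, and the $L^4$ bound follows.

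Summing the pointwise bounds gives $|K_\tau|\lesssim h^{-2}\tau^{-1}\delta^{-1/2}\min(R^{1/6},R^{1/2})$. The minimum is at most $R^{1/4}$. Using also \eqref{times} and Young's inequality, we obtain
\[
\|K_\tau\|_{\infty,\infty}\lesssim h^{-2}\tau^{-1}(\lambda N)^{1/4},\qquad\|K_\tau\|_{2,\infty}\lesssim h^{-2-\epsilon}(\lambda/N^3)^{1/6}.
\]
Take the geometric mean of the last bound and the bound $Nh^{-2-\epsilon}$ from \eqref{easy}. Since $\lambda N^3=\tau^3/h\le\tau/h$, we arrive at
\[
\|K_\tau\|_{\infty,\infty}\lesssim h^{-2}\tau^{-1}(\tau/h)^{1/4},\qquad\|K_\tau\|_{2,\infty}\lesssim h^{-2-\epsilon}(\tau/h)^{1/12}.
\]
As $\frac1{12}<\frac2{21}$ and $\frac14+\frac9{12}=1$, Theorem \ref{kernel} follows from \eqref{interp} in this regime.

\subsection{Many reflections: $N>C_0\delta^{-1/2}$}
Now $|\Phi''+\theta''|\simeq N$. Van der Corput's lemma in \eqref{modes} gives
\begin{equation}\label{sup}
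|K_\tau|\lesssim h^{-2}\tau^{-1}\delta^{-1/2}.
\end{equation}
Together with \eqref{L2}, this proves the $L^4$ bound. The two remaining bounds use the curvature of the sphere. Put
\begin{equation}\label{AB}
A=N\delta,\qquad B=N\delta^{3/2}\tau^{-2},\qquad M=\min\big\{1,\ A,\ ((1+A)B)^{1/6}\big\}.
\end{equation}

\begin{prop}\label{inc}
Let $\tau$ be small, $N=\tau/\alpha\ge2$ and $\delta^{-1/2}\le N\le\delta^{-3/2}$. Let $\alpha_1\simeq\alpha$, $\kappa_1\simeq\alpha^3$ and $\kappa_2\simeq\alpha^4$. Given measurable maps $\sigma,\sigma':\R\to S^2$, let $\Gamma$ be the set of $(t,t')$ such that $u=t-t'\simeq\tau$ and
\begin{equation}\label{rel}
d(\sigma(t),\sigma'(t'))=u+\kappa_1\xi+\kappa_2\frac{\xi^2}u+O(\alpha^3\delta^{3/2})\quad\text{for some }\xi\in\frac u{\alpha_1}+\Z,\ |\xi|\lesssim A .
\end{equation}
Then the operator with kernel $\tau^{-1}1_\Gamma$ has norm $\lesssim M\log^3N$ on $L^2(\R)$, uniformly in $\sigma,\sigma'$.
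\end{prop}

The proof is in the Appendix.

\begin{lemma}\label{L2inf}
We have $\|K_\tau\|_{2,\infty}\lessapprox h^{-2}\delta^{-1/2}M$.
\end{lemma}
\begin{proof}
Let $\tilde\delta=h^{-\epsilon}\delta$. If $N>\tilde\delta^{-3/2}$, then $M\ge h^{C\epsilon}$ and \eqref{sup} suffices. So assume $N\le\tilde\delta^{-3/2}$. Then $\tilde\delta$ is small and $N\le\lambda$. Put $e=(N\tilde\delta^{3/2})^{1/2}$, so that $\tilde\delta^{1/2}\le e\le N\tilde\delta$.

We may insert $\chi(\Phi'/e)$ in \eqref{modes}. Indeed, on the complementary part each integration by parts gains $(\lambda e)^{-1}(\delta^{-1}+N/e)\lesssim h^{\epsilon/2}$. On the remaining support $|\Phi|\lesssim N\le\lambda$. By \eqref{mu}, the summand at fixed $v$ is then $e^{i\pi k(\Phi+\theta)}$ times a bump in $k$ at scale $\lambda$. Its sum is negligible unless $\dist(\Phi+\theta,2\Z)\le h^{-\epsilon}/\lambda$. Since $|\theta|+\lambda^{-1}\lesssim\delta^{3/2}$, the kernel is negligible unless
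\[
|\Phi'(v)|\lesssim e,\qquad|\Phi(v)-2n|\lesssim\tilde\delta^{3/2}\qquad\text{for some }v\in V,\ n\in\Z.
\]
The identity $\mu\Phi=t\omega-\varphi\nu$, with $\mu=\Psi(\nu,\omega)$, and its $\mu$-derivative at fixed $\nu$ read
\[
\Phi=\frac{t-\varphi\cos\beta}{\sin\beta-\beta\cos\beta},\qquad\Phi-v\Phi'=\frac t{\sin\beta}.
\]
Consequently
\[
|t-2n\sin\beta|\lesssim\alpha e,\qquad\varphi=2n\beta+\frac{t-2n\sin\beta}{\cos\beta}+O(\alpha^3\tilde\delta^{3/2}).
\]
The main term of $\varphi$ is the tangent line to $F(t)=2n\arcsin(t/2n)$ at $2n\sin\beta$. As $|F''|\lesssim\alpha^2/\tau$, we get $\varphi=F(t)+O(\alpha^3\tilde\delta^{3/2})$.

Put $\xi=t/(2\sin\beta_0)-n$. Since $|\beta-\beta_0|\lesssim\alpha\delta$, we have $|\xi|\lesssim N\tilde\delta$. Moreover
\[
F(t)=t\,f\Big(\frac{2\xi\sin\beta_0}t\Big),\qquad f(x)=\frac{1-x}{\sin\beta_0}\arcsin\frac{\sin\beta_0}{1-x},
\]
where $f'(0),f''(0)\simeq\alpha^2$ and $f'''=O(\alpha^2)$ near $0$. Expand $f$ to second order. The remainder in $F$ is $O(\alpha^3N\tilde\delta^3)=O(\alpha^3\tilde\delta^{3/2})$. In the time variable $u=f(0)t$, we obtain the relation \eqref{rel} for $\varphi$, with $\alpha_1=2\beta_0$ and with $\tilde\delta$ in place of $\delta$.

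Linearizing the two spatial suprema shows that $\|K_\tau\|_{2,\infty}$ is controlled by the $L^2$ operator norms of the kernels $K_\tau(t-t',x(t),x'(t'))$, with $x(\cdot)$ and $x'(\cdot)$ measurable. We conclude by \eqref{sup} and Proposition \ref{inc}.
\end{proof}

Considering $A\le1$ and $A\ge1$ separately, we see that $M^7\lesssim AB$. Hence also $M^9\lesssim A^2B$. By Lemma \ref{L2inf}, \eqref{sup}, \eqref{interp} and \eqref{delta},
\begin{align*}
\|K_\tau\|_{2,\infty}&\lessapprox h^{-2}\delta^{-1/2}(AB)^{1/7}=h^{-2}(\alpha^2\delta)^{-1/7}\lesssim h^{-2-2/21},\\
\|K_\tau\|_{20/9,\infty}^{10}&\lessapprox h^{-20}\tau^{-1}\delta^{-5}A^2B=h^{-20}(\alpha^2\delta)^{-3/2}\lesssim h^{-21}.
\end{align*}
This proves Theorem \ref{kernel}.\qed

\section{The counterexamples}\label{cex}

\subsection{Proof of Theorem \ref{lower} and of the lower bound in Theorem \ref{main}}
It remains to show that, under Assumption \ref{as}, the estimate \eqref{str} with $s<\frac32$ implies
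\begin{equation}\label{goal}
s\ge\gamma+\frac1{21}\Big(\frac{20}q+\frac{16}r-9\Big)=\frac{15}{14}-\frac1{21q}-\frac{47}{21r}.
\end{equation}

\paragraph{Choice of an approximate solution.}
Consider the geodesic of $\partial\Omega$ issued from the point of Assumption \ref{as}, in the corresponding principal direction. Let $(y,z)$ be Fermi coordinates along it, and let $x$ be the distance to $\partial\Omega$. Then, with $\kappa(0)>0$,
\begin{multline}\label{lap}
\Delta=\partial_x^2+(1+\kappa(y)x)\partial_y^2+\partial_z^2\\
+O(x^2+z^2)\partial_y^2+O\big(x(x+|y|+|z|)\big)\partial_y\partial_z+O(x)\partial_z^2+O(1)\nabla .
\end{multline}
We take
\[
a=h^{10/21},\qquad\tau=h^{1/21},\qquad\lambda=a^{3/2}/h=h^{-2/7},
\]
so that $a^2\tau=h$ and $\tau a^{-1/2}=\lambda^{2/3}$. Let $c_0$ be a small constant. For $\eta\in[1/h,2/h]$ put
\[
m_k=z_k^{3/2}-a^{3/2}\eta,\qquad\xi_k=\frac{m_k}{3a},\qquad E_k=\frac{z_k\eta^{4/3}+\xi_k^2}{2\eta}.
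\]
With $\chi\in C_0^\infty$ equal to $1$ on $[-4,4]$, define
\[
V_\eta(X,Y,Z)=\chi(X/a)\chi(Z/a)\sum_{|m_k|\le c_0\lambda^{1/3}}\Ai(\eta^{2/3}X-z_k)\,e^{i(\xi_kZ-E_kY)} .
\]
Each term of the sum vanishes at $X=0$ and is annihilated by $2i\eta\partial_Y+\partial_X^2+\partial_Z^2-\eta^2X$. The tilt $\xi_k$ is chosen so that the terms in $m_k^2$ cancel in the Taylor expansion of $E_k$:
\begin{equation}\label{E}
E_k=\frac{a\eta}2+\frac{m_k}{3a^{1/2}}+O(a^{-1/2}\lambda^{-1}).
\end{equation}

We account for the variation of $\kappa$ by the classical lens transform. Let $L=\kappa^{-1/3}$, $X=x/L(y)$, $Z=z/L(y)$ and $Y=\int_0^yL^{-2}$. Set
\[
w_\eta=\chi(y/\tau)L^{-1}e^{i\eta\frac{L'}{2L}(x^2+z^2)}V_\eta(X,Y,Z),\qquad u=\int_{1/h}^{2/h}e^{i\eta(y-t)}w_\eta\,d\eta .
\]
Then $u$ satisfies the Dirichlet condition. If the three cut-offs are omitted, direct differentiation gives
\begin{equation}\label{lens}
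(2i\eta\partial_y+\partial_x^2+\partial_z^2-\eta^2\kappa x)w_\eta=-\eta^2\frac{L''}L(x^2+z^2)w_\eta .
\end{equation}

\paragraph{$L^2$ bounds.}
We claim that
\begin{equation}\label{err}
\|u\|_{L^2(\R\times\Omega)}\lesssim1,\qquad\|\square u\|_{L^2(\R\times\Omega)}\lesssim(h\tau)^{-1}=a^2h^{-2}.
\end{equation}
Use Plancherel's theorem in $t$. The $\xi_k$ are $\gtrsim1/a$ apart, so the terms of $V_\eta$ are almost orthogonal in $Z$. Each Airy factor has squared norm $\simeq a\lambda^{-1/3}$ in $L^2(X>0)$. Hence
\[
\|u\|^2\lesssim h^{-1}\cdot\tau\cdot\lambda^{1/3}\cdot a\lambda^{-1/3}\cdot a=1 .
\]
In this estimate, multiplication by $x$ or $z$ costs $a$, and multiplication by $y$ costs $\tau$. The derivatives $\partial_x,\partial_y,\partial_z$ of $w_\eta$ cost $a^{1/2}/h$, $a/h$ and $\lambda^{1/3}/a=a/(h\tau)$, respectively. The following contributions to $\square u$ are therefore $O(a^2h^{-2})$:
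\begin{itemize}
\item the second line of \eqref{lap}, and the right side of \eqref{lens};
\item the terms $2i\eta\kappa x\,\partial_yw_\eta$ and $(1+\kappa x)\partial_y^2w_\eta$;
\item the commutators of the operator in \eqref{lens} with $\chi(y/\tau)$ and $\chi(Z/a)$.
\end{itemize}
The only other contribution is the commutator with $\chi(X/a)$, which is exponentially small. This proves \eqref{err}.

\paragraph{Lower bound.}
Put $\Xi=\frac13(Z/a-Y/a^{1/2})$. By \eqref{E},
\[
\xi_kZ-E_kY=-a\eta Y/2+m_k\Xi+O(\lambda^{-1/3}).
\]
Given $t\in[0,\tau]$, choose an integer $n=O(\lambda^{2/3})$ with $|4n+a^{-1/2}Y|_{y=t}|\le2$. Consider the points near the origin where
\[
|X-a|\le c_0h^{2/3},\quad|\Xi-\tfrac43n|\le\lambda^{-1/3},\quad\Big|y+\frac{L'}{2L}(x^2+z^2)-\frac{aY}2-\frac43na^{3/2}-t\Big|\le c_0h .
\]
They form a set of volume $\simeq h^{5/3}a\lambda^{-1/3}$. On it $y=t+O(a\tau)$ and $|Z|\le3a$, so all the cut-offs equal $1$. The arguments of the Airy functions are $O(c_0)$. By \eqref{mu},
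\[
m_k\Xi=-\tfrac43na^{3/2}\eta-\tfrac{\pi n}2+O(c_0)\pmod{2\pi}.
\]
All the contributions to $u$ thus have the same phase, up to $O(c_0)$. Since $\Ai(0)>0$, we get $|u|\gtrsim h^{-1}\lambda^{1/3}$ on this set. Lemma \ref{tr}, applied to $\bar u$, and \eqref{err} give
\[
\tau^{1/q}\,h^{-1}\lambda^{1/3}\,(h^{5/3}a\lambda^{-1/3})^{1/r}\lesssim h^{-s}\tau^{-1/2}.
\]
Letting $h\to0$ yields \eqref{goal}. Theorems \ref{main} and \ref{lower} are proved.\qed

\subsection{Proof of Proposition \ref{cyl}}
Use cylindrical coordinates $(\rho,\vartheta,z)$. Take $\alpha=h^{2/9}$, $a=\alpha^2$ and $\lambda=\alpha^3/h=h^{-1/3}$. Let $G$ now be the inverse function of $\Psi(1,\cdot)$, and put $G_i=G^{(i)}(\alpha^3)$. Then $G_2<0$, and $|G^{(i)}|\simeq\alpha^{2-3i}$ near $\alpha^3$ for $i=1,2,3$.

Consider the integers $\nu\in[1/h,2/h]$ and $k$ for which $m=\mu_k-\alpha^3\nu$ satisfies $|m|\le c_0\lambda^{1/3}$. Put $\xi=m\sqrt{-G_0G_2}$. By \eqref{olver},
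\[
j_{\nu,k}=G_0\nu+G_1m+\frac{G_2m^2}{2\nu}+O(h^{1/9}),\qquad\omega:=(j_{\nu,k}^2+\xi^2)^{1/2}=G_0\nu+G_1m+O(h^{1/9}).
\]
With $\psi$ as in Lemma \ref{short}, and $\chi=1$ on a large interval, set
\[
u=\psi(t)\chi(z/a)\sum_{\nu,k}h^{-1/3}J_\nu(j_{\nu,k}\rho)\,e^{i(t\omega-\nu\vartheta+\xi z)}.
\]
The sum is an exact Dirichlet wave, and its terms are orthogonal on the disc. As $|\xi|/a\lesssim1/h$, we find $\|u\|_{L^2}+h\|\square u\|_{L^2}\lesssim h^{-1/18}$.

Given $t\in[0,1]$, choose an integer $n$ with $|G_1t-2n|\le1$. As above, the terms add coherently where
\[
|G_0\rho-1|\le c_0h^{2/3},\qquad|G_1t+z\sqrt{-G_0G_2}-2n|\le\lambda^{-1/3},\qquad|G_0t-\vartheta-2n\alpha^3|\le c_0h .
\]
So $|u|\gtrsim h^{-10/9}$ on a set of volume $\simeq h^{20/9}$. Lemma \ref{tr} with $\tau=1$ gives
\[
s\ge\frac{19}{18}-\frac{20}{9r}=\gamma+\frac19\Big(\frac9q+\frac7r-4\Big),
\]
as claimed.\qed

\section{Appendix: proof of Proposition \ref{inc}}
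We may restrict $t$ and $t'$ to an interval of length $O(\tau)$. Let $J$ be its double. We measure sets of times with $dt/\tau$. The \emph{degree} of $t'$ is the measure of its set of neighbors $\{t:(t,t')\in\Gamma\}$, and similarly for $t$.

All degrees are $\lesssim\min(1,A)$, so Schur's test bounds the norm by the same quantity. This suffices if $N\le\delta^{-3/4}$, since then $A^6\le B$. We therefore assume $N\ge\delta^{-3/4}$, which implies $B\ge\max(\delta^{3/4},N^{-1})$. In particular we may take $N$ large.

Put $A_1=1+A$, and let $F_m$ be the set of $t'$ of degree at least $m$. We will prove
\begin{equation}\label{claim}
|F_m|\lesssim A_1Bm^{-5}\log^3N .
\end{equation}
The symmetry $(t,t')\mapsto(-t',-t)$ gives the same bound for the variable $t$. The proposition follows from this. Indeed, let $m_0=(A_1B)^{1/6}$. The part of $\Gamma$ where both degrees are at most $m_0$ has norm at most $m_0$, by Schur's test. The rest has measure $\lesssim m_0^2\log^3N$ by \eqref{claim}, and we use its Hilbert--Schmidt norm.

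In proving \eqref{claim} we may assume $m\lesssim\min(1,A)$ and $m^5\ge A_1B$. Then
\begin{equation}\label{small}
A_1/N\ll m^2,\qquad\eta:=N\delta^2\le\delta^{1/2}\ll m .
\end{equation}
Below, $c$ denotes small positive constants.

\paragraph{Step 1: classes.}
Divide $\R$ into \emph{cells} $[p\alpha_1,(p+1)\alpha_1)$, $p\in\Z$. Let $s,s'$ be the fractional parts of $t/\alpha_1$ and $t'/\alpha_1$. On $\Gamma$ choose measurably $\xi=s-s'+j(t,t')$ as in \eqref{rel}, with $j$ an integer of size $O(A_1)$.

Let $t'$ be a common neighbor of points $t_1,t_2,\dots$. Its \emph{class} is the list of integers $j_i=j(t_i,t')-j(t_1,t')$. Put
\[
v_i=s_i+j_i,\qquad v'=s'-j(t_1,t'),\qquad x_i=t_i+\kappa_1v_i,\qquad x'=t'+\kappa_1v'.
\]
Then $\xi(t_i,t')=v_i-v'$, and $v_i,x_i$ depend on $t'$ only through its class. Write $\sigma_i=\sigma(t_i)$ and $d_i=d(\sigma_i,\sigma'(t'))$. By \eqref{rel},
\begin{equation}\label{coarse}
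d_i=x_i-x'+O(\alpha^3\eta).
\end{equation}
Let $\vartheta_{ik}$ be the angle at $\sigma'(t')$ between the geodesics to $\sigma_i$ and $\sigma_k$. The law of cosines gives
\begin{equation}\label{cos}
g_{ik}:=\cos(d_i-d_k)-\sigma_i\cdot\sigma_k=\sin d_i\sin d_k\,(1-\cos\vartheta_{ik})\ge0 .
\end{equation}
Suppose that $|t_i-t_k|\gtrsim m\tau$ and $g_{ik}\le Rm\alpha^3\tau$, with $R\gtrsim1$. Then $d_i-d_k$ has the size and the sign of $t_i-t_k$, and $|d_i-d_k|=d(\sigma_i,\sigma_k)+O(R\alpha^3)$. By \eqref{coarse},
\begin{equation}\label{det}
j_i-j_k\text{ is then determined by }(t_i,t_k)\text{ up to }O(R).
\end{equation}

Let $\vartheta_0=(m\alpha^3/\tau)^{1/2}$. When $A>1$, we call $t'\in F_m$ \emph{narrow} if it has a set $\mathcal N(t')$ of neighbors, of measure at least $m/2$, whose directions from $\sigma'(t')$ all lie within $\vartheta_0$ of one direction. Otherwise we call it \emph{broad}. When $A\le1$, every $t'\in F_m$ is declared narrow, and $\mathcal N(t')$ is its full set of neighbors.

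\paragraph{Step 2: broad points.}
For a broad $t'$, consider the triples of neighbors such that $|t_i-t_k|\ge cm\tau$ for $i\neq k$ and $Q:=\max g_{ik}\ge cm\alpha^3\tau$. They have measure $\gtrsim m^3$.

Conversely, fix a triple, and a class containing a point $t'_0$ for which the triple has these properties. Freeze the $g_{ik}$ at their values for $t'_0$, and write $Q=Rm\alpha^3\tau$. For any other $t'$ of the class, the $g_{ik}$ change by $O(\tau\alpha^3\eta)$, which is $O(Q)$.

The Gram determinant of three tangent vectors at $\sigma'(t')$ vanishes. By \eqref{cos}, this means that
\[
y_1^2+y_2^2+y_3^2-2(y_1y_2+y_2y_3+y_3y_1)+2g_{12}g_{23}g_{31}=0,
\]
where $y_1=g_{23}\sin d_1$, and cyclically. Let $\Pi(x)$ be the left side with the frozen $g_{ik}$, and with $x_i-x$ in place of $d_i$. Since $Q\lesssim\tau^2$, every $t'$ of the class satisfies $|\Pi(x')|\lesssim\tau^3Q\alpha^3\eta$.

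On the other hand, $\sup_J|\Pi|\gtrsim(m\tau Q)^2$. To see this, label the points so that $x_1>x_2>x_3$. Then
\[
\Pi(x_2)\ge\big(g_{23}\sin(x_1-x_2)+g_{12}\sin(x_2-x_3)\big)^2,
\]
which suffices unless $g_{12},g_{23}\ll g_{13}$. In that case, if $x_2-x_3\ge x_1-x_2$, we use
\[
\Pi(x_3)\ge\big(g_{13}\sin(x_2-x_3)-g_{23}\sin(x_1-x_3)\big)^2,
\]
and otherwise we use $\Pi(x_1)$ in the same way.

Now $\Pi(x)/\cos^2(x-x_1)$ is a quadratic polynomial in $\tan(x-x_1)$. So $x'$ lies in two intervals of measure $\lesssim(\eta/(m^3R))^{1/2}$. Passing from $x'$ to $t'$ adds $O(\alpha^2\delta)$. By \eqref{det}, at most $C\min(R,A)^2$ classes have parameter at most $R$. Summing dyadically in $R$, the points $t'$ associated with our triple have measure
\[
\lesssim m^{-3/2}\eta^{1/2}A^{3/2}+A^2\alpha^2\delta\lesssim m^{-3/2}AB .
\]
By Fubini's theorem, the broad points have measure $\lesssim ABm^{-9/2}$.

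\paragraph{Step 3: narrow points.}
A \emph{box} is a quadruple with $t_1,t_2$ in one cell and $t_3,t_4$ in another, such that
\[
\ell_1:=|t_1-t_3|/\tau\ge cm,\qquad\ell_2:=\min\big(\dist(s_1-s_2,\Z),\dist(s_3-s_4,\Z)\big)\ge cm .
\]
We measure boxes by $N^{-2}\sum ds_1ds_2ds_3ds_4$, where the sum is over pairs of cells.

For a narrow $t'$, the boxes contained in $\mathcal N(t')$ have measure $\gtrsim m^4$. Indeed, discard the cells in which $\mathcal N(t')$ has density less than a small multiple of $m$. This removes at most half of its measure. A remaining cell of density $m_p$ contains separated pairs of measure at least $m_p^2/2\gtrsim m\,m_p$. Summing over separated pairs of cells gives the assertion.

For a given box, the narrow points $t'$ such that $\mathcal N(t')$ contains the box fall into $O(1)$ classes. This is clear if $A\le1$. Otherwise it follows from \eqref{det} with $R\simeq1$, applied to the pairs $(1,3)$, $(2,3)$ and $(1,4)$. We show in Step 4 that each class has measure
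\begin{equation}\label{class}
\lesssim\frac Bm+\frac{B\log N}{\ell_1\ell_2}.
\end{equation}
The integral of $(\ell_1\ell_2)^{-1}$ over the boxes is $O(\log^2N)$. So the narrow points have measure $\lesssim Bm^{-5}\log^3N$, and \eqref{claim} follows.

\paragraph{Step 4: proof of \eqref{class}.}
Four vectors of $\R^3$ are linearly dependent. Write $\sum a_i\sigma_i=0$ with $\max|a_i|=1$. Taking the scalar product with $\sigma'(t')$ gives $\sum a_i\cos d_i=0$.

Let $y$ be the left endpoint of the cell of $t'$. With $\sinc x=(\sin x)/x$, put
\[
S_1=S_2=\sinc(t_1-y),\qquad S_3=S_4=\sinc(t_3-y),\qquad L(x)=\sum a_i\cos(x_i-x),
\]
and let $e=\tau\alpha^3\delta^{3/2}=\alpha^4\tau^2B$. We have $\sin(x_i-x')/(t_i-t')=S_i+O(\alpha\tau)$. Also
\begin{equation}\label{absorb}
\kappa_2A_1^2\,\alpha\tau\lesssim e,
\end{equation}
because $\alpha A=\tau\delta$ and $\alpha\le N^{-1}\le\delta^{3/4}$. Inserting \eqref{rel} and expanding the cosines, we obtain
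\begin{equation}\label{fine}
L(x')=\kappa_2\sum a_i(v_i-v')^2S_i+O(e).
\end{equation}

Suppose first that $\sup_J|L|\ge Ne$. The right side of \eqref{fine} is $O(\alpha^4A^2)$, and $L$ is a combination of $\cos x$ and $\sin x$. So $x'$, and hence $t'$, lies in an interval of measure
\[
\lesssim\alpha^4A^2/(Ne)=\delta^{1/2}\le B/A\lesssim B/m .
\]

Suppose now that $\sup_J|L|<Ne$. Then $|L'|\lesssim e/\alpha$ on $J$, so $L(x')=L(y)+O(e)$. Put $b=a_1+a_2$ and $b'=a_3+a_4$. We have
\[
L(t_3)=b\cos(t_1-t_3)+b'+O(\alpha\tau),\qquad L'(t_3)=b\sin(t_1-t_3)+O(\alpha).
\]
The left sides are $O(\alpha\tau)$ and $O(\alpha)$, respectively. Hence $|b|+|b'|\lesssim(\ell_1N)^{-1}$ and $|b+b'|\lesssim\alpha\tau$. It follows that
\[
\sum a_iS_i=(b+b')S_3+b(S_1-S_3)=O(\alpha\tau).
\]
By \eqref{absorb}, the term in $v'^2$ may be dropped from \eqref{fine}. For $t'$ in a given cell, \eqref{fine} therefore confines $v'$ to an interval of length $\lesssim\tau^2B/|f(y)|$, where
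\[
f(y)=DS_1+D'S_3,\qquad D=a_1v_1+a_2v_2,\qquad D'=a_3v_3+a_4v_4 .
\]
Since $v'\equiv s'$ modulo $1$, the class occupies a fraction $\lesssim\tau^2B/|f(y)|$ of that cell.

Now $\max(|a_1|,|a_3|)\ge\frac12$. Moreover, $D$ and $D'$ differ from $a_1(v_1-v_2)$ and $a_3(v_3-v_4)$ by $O(A_1/(mN))$. By \eqref{small}, $|D|+|D'|\gtrsim\ell_2$.

The curvature of the sphere enters through the fact that $(\log\sinc)''$ is close to $-\frac13$ near $0$. It shows that $S_1/S_3$, which is close to $1$, has a $y$-derivative of size $\simeq\ell_1\tau$. So either $|D|\le|D'|/2$ and $|f|\gtrsim\ell_2$, or $f/S_3$ is monotone with derivative of size $\gtrsim\ell_1\ell_2\tau$. In both cases, for some $y_*\in J$,
\[
|f(y)|\gtrsim\ell_1\ell_2\,\tau\,|y-y_*| .
\]
Summing over the cells, the class has measure
\[
\lesssim\frac1N\sum_y\min\Big(1,\frac{B\tau}{\ell_1\ell_2|y-y_*|}\Big)\lesssim\frac1N+\frac{B\log N}{\ell_1\ell_2}.
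\]
As $N^{-1}\le B$, this proves \eqref{class}, and with it Proposition \ref{inc}.\qed

\end{document}
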